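\documentclass[12pt]{article}
\usepackage[a4paper,total={17cm,25cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\K}{\mathcal K}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\bph}{\boldsymbol\varphi}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\bka}{\boldsymbol\kappa}
\newcommand{\bm}{\mathbf m}
\newcommand{\tO}{\widetilde O}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Arnold diffusion in all analytic deformations\\ of ellipsoidal billiards}
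\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Analytic deformations of an ellipsoid with distinct semi-axes in $d$-dimensional Euclidean space are considered, for any $d\ge3$. The following alternative is proven. Either all the deformed tables are ellipsoids, or, for every small non-zero value of the parameter, the billiard has trajectories whose caustics drift by an amount independent of that value. No genericity, symmetry or transversality is assumed. For $d=3$, the billiard also has positive topological entropy in the second case. The drift occurs near the lines which meet a focal quadric. By analytic continuation along a family of elliptic curves, the Melnikov potential of these lines is shown to have two independent harmonics unless the perturbation is quadratic. Two such harmonics are then shown to force diffusion, however degenerate the splitting of the separatrices is.
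\end{abstract}

\section{Introduction}

This paper determines which analytic deformations of an ellipsoid destroy the conservation of caustics. All segments of a billiard trajectory within
\begin{equation}\label{eq:E}
\E:\quad Q(x)=\frac{x_1^2}{a_1}+\dots+\frac{x_d^2}{a_d}=1,\qquad 0<a_1<\dots<a_d,
\end{equation}
touch the same $d-1$ confocal quadrics. Denote by $\bal(\ell)=(\alpha_1\le\dots\le\alpha_{d-1})$ the parameters of the confocal quadrics touching a line $\ell$. After a deformation of size $\eps$, one reflection changes $\bal$ only slightly. We show that, for $d\ge3$, these changes add up to a quantity of order one, unless the table remains an ellipsoid.

\subsection{Ellipsoids and the tables near them}

The dynamics within $\E$ is understood in great detail, see \cite{Moser,DRbook}. Dragovi\'c and Radnovi\'c \cite{DR} described its periodic trajectories through extremal polynomials, and proved that the frequency map is injective for each type of caustics. Such non-degeneracy is the starting point of perturbation theory.

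In the plane, the invariant curves of KAM theory separate the phase space and prevent any drift. There the central question is that of Birkhoff, whether only ellipses are integrable. It was answered near ellipses by Kaloshin and Sorrentino \cite{KS} and, for any interval of rotation numbers near a non-circular ellipse, by Huang \cite{Huang}. A proof for tables integrable near the boundary is given in \cite{OAI}.

In higher dimensions, Delshams, Fedorov and Ram\'irez-Ros \cite{DFR} and Bolotin, Delshams and Ram\'irez-Ros \cite{BDR} studied the trajectories homoclinic to the diameter of a perturbed ellipsoid, including the splitting of separatrices under entire perturbations. Positive entropy is known for generic convex tables \cite{BDLGT,BFLS}.

\subsection{Arnold diffusion}

For $d\ge3$ the invariant tori do not separate the phase space, and the instability discovered by Arnold \cite{Arnold} becomes possible. Near a normally hyperbolic manifold, it has been established for generic perturbations or under non-degeneracy conditions \cite{CY,Tre,GT,GLS,CL}, and for a pendulum and a rotor coupled by two harmonics \cite{DS}. For billiards, the closest work is that of Clarke and Turaev \cite{CT}. They found trajectories approaching the boundary in generic analytic convex bodies whose boundary carries a hyperbolic closed geodesic with a transverse homoclinic. Energy growth in time-dependent tables near an ellipse was obtained in \cite{DFT}. These results do not decide whether a given deformation of $\E$ is unstable.

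\subsection{Overview of the results}

\begin{theorem}\label{th:main}
Let $d\ge3$, and let $\E_\eps$ be real-analytic hypersurfaces depending analytically on $\eps$, with $\E_0=\E$. Then either all $\E_\eps$ with small $\eps$ are ellipsoids, or there are $\delta,c>0$ such that, for every sufficiently small $\eps\ne0$:
\begin{itemize}
\item[(a)] some billiard trajectory within $\E_\eps$ has segments $\ell,\ell'$ with $|\bal(\ell')-\bal(\ell)|>\delta$;
\item[(b)] if $d=3$, the topological entropy of the billiard map is at least $c/\bigl|\log|\eps|\bigr|$.
\end{itemize}
\end{theorem}

This follows from a statement which is stable under smooth changes of the perturbation. Call a function \emph{quadratic on $\E$} if it coincides on $\E$ with a polynomial of degree at most two.

\begin{theorem}\label{th:cone}
Let $d\ge3$, and let $P$ be real-analytic near $\E$ and not quadratic on $\E$. There are $\delta,c>0$ such that (a) and (b) hold for each hypersurface
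\begin{equation}\label{eq:table}
\widetilde Q(x)=1+\eps\widetilde P(x),
\end{equation}
provided that $\eps>0$ is small, the ellipsoid $\widetilde Q=1$ is close to $\E$, and $\widetilde P$ is $C^\infty$-close to $P$.
\end{theorem}

In Section \ref{sec:focal} we describe the homoclinic manifold formed by the lines meeting a focal quadric, and its Melnikov potential. In Section \ref{sec:elliptic} we prove that this potential has two independent harmonics whenever $P$ is not quadratic, see Theorem \ref{th:harmonics}. This does not provide a transverse homoclinic intersection, nor does it imply that one homoclinic excursion changes the caustics to first order. Section \ref{sec:double} shows that a suitable pair of consecutive excursions does both. The drift is obtained in Section \ref{sec:drift}, and the entropy in Section \ref{sec:three}.

Several ideas come from earlier work. Pairs of excursions are orbits of the separatrix map, as in \cite{Tre}, and the first-order formula for one excursion is that of \cite{DLS}. The use of recurrence instead of transition chains is from \cite{GT,GLS}. The separation of resonant harmonics in Section \ref{sec:drift} follows Nekhoroshev \cite{Nekh}. Proposition \ref{prop:planar} is a twisted analogue of the linear classification in \cite{Huang}, and the differentiation with respect to the caustic in its last step is taken from there. Maximal strips and finite chains of reflections are also used in \cite{OAI}, and the elimination in its first step is Abel's method for functional equations.

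\section{Lines meeting a focal quadric}\label{sec:focal}

\subsection{Integrals. Planar trajectories.}

The billiard map $T_0$ of $\E$ acts on the symplectic manifold of oriented lines crossing $\E$. For the line through $x$ with unit direction $v$, set
\[
F_j=v_j^2+\sum_{k\ne j}\frac{(x_jv_k-x_kv_j)^2}{a_j-a_k}.
\]
These functions commute and are preserved by $T_0$. They determine $\bal$ and are determined by it \cite{Moser}. Functions of the $F_j$ will be called \emph{integrals}. If $b(\ell)$ is the point where $\ell$ leaves $\E$, then the Joachimsthal quantity $\mathcal J=\sum b_jv_j/a_j>0$ is an integral.

Let $\Gamma$ be the section of $\E$ by the $(x_2,x_3)$-plane. For $a_1<\alpha<a_2$, let $\gamma_\alpha$ be the circle of positively oriented tangents to the ellipse in this plane which is confocal with $\Gamma$ and has parameter $\alpha$. For $j\ge4$, the quadratic part of $F_j$ along $\gamma_\alpha$ is positive definite in $(x_j,v_j)$. Thus, among the lines of the hyperplane $x_1=0$, the circle $\gamma_\alpha$ is a non-degenerate elliptic orbit of an analytic integrable system.

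By the normal form theorem \cite{Ito}, it has there an invariant neighbourhood $\Lambda$ with real-analytic coordinates $(\phi,\alpha,\zeta_4,\dots,\zeta_d)$, $\zeta_j\in\mathbf C$, with the following properties. The level sets of the integrals are the orbits of the torus $\T^{d-2}$ which rotates $\phi$ and the $\zeta_j$, and this action is generated by analytic integrals $I\in\R^{d-2}$. For $d=3$, $\Lambda$ is an annulus. On the regular tori we write $\bph=(\phi,\arg\zeta_4,\dots,\arg\zeta_d)$. The map $T_0$ rotates $\Lambda$ by an analytic vector $\brho(I)$.

The frequency map of the billiard within $\E\cap\{x_1=0\}$ is an affine function of $\brho$, and it is injective on each connected set of non-degenerate caustics \cite{DR}. Hence, for almost every $I$, the matrix $\partial\brho/\partial I$ is invertible and $\brho/2\pi$ is Diophantine. We call such $I$ \emph{typical}.

\subsection{The homoclinic manifold}

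If $\Lambda$ is small, its lines cross the focal quadric
\[
\mathcal F:\quad x_1=0,\qquad\sum_{k\ge2}\frac{x_k^2}{a_k-a_1}=1
\]
transversally. Let $\ell\in\Lambda$ enter $\mathcal F$ at $y$, with direction $v_{\rm tan}+v_{\rm nor}\mathbf n$, where $\mathbf n$ is the inner unit normal to $\mathcal F$ in the hyperplane. Consider the lines through $y$ with directions
\[
v_{\rm tan}+v_{\rm nor}(\mathbf n\cos\vartheta+\mathbf e_1\sin\vartheta).
\]
They form an immersed hypersurface $W\cong\Lambda\times\R\mathbf P^1$, on which $F_1=0$. For $\vartheta=0$ we get $\ell$. For $\vartheta=\pi$ we get its reflection off $\mathcal F$, which is again in $\Lambda$. This reflection preserves the integrals, so it rotates $\Lambda$ by an analytic vector $\bka(I)$. Near $\Lambda$, the function $F_1$ is the product of defining functions of the two transverse sheets of $W$.

\begin{lemma}\label{lem:W}
For small $\Lambda$, there is an analytic fibre coordinate $\xi\in\R\mathbf P^1$ on $W$, equal to $0$ for $\vartheta=0$ and to $\infty$ for $\vartheta=\pi$, such that
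\[
T_0(\bph,I,\xi)=(\bph+\brho(I),\,I,\,-e^{\sigma(I)}\xi),\qquad\sigma>0.
\]
Put $\tau=\log|\xi|$. The integrals $I$ can be extended, and $F_1$ can be multiplied by a non-vanishing integral to give an integral $F$, so that the Hamiltonian fields of $I$ and $F$ on $W$ are $\partial_{\bph}$ and $\partial_\tau$.
\end{lemma}

\begin{proof}
Hamilton's equations for $F_1$ at a line of $W$ show that $y$ and $v_{\rm tan}$ stay fixed, and that
\[
\dot\vartheta=2v_{\rm nor}\Bigl(\sum_{k\ge2}\frac{y_k^2}{(a_k-a_1)^2}\Bigr)^{1/2}\sin\vartheta .
\]
The coefficient of $\sin\vartheta$ is an eigenvalue at an equilibrium. It is preserved by the commuting flows, hence it is an integral. Dividing $F_1$ by it, we get an integral $F$ with the field $t\partial_t$, where $t=\tan(\vartheta/2)$.

The map $T_0$ and the flows of the integrals commute with this field. So they permute its unstable curves and act linearly on $t$. The time $2\pi$ map of $I_k$ multiplies $t$ by a positive integral $e^{2\pi s_k}$. Replacing $I_k$ by $I_k-s_kF$, we obtain a torus action on $W$. Averaging $\log|t|$ over the torus gives an invariant coordinate $\xi$, which $T_0$ multiplies by an integral. That integral is negative, because each chord crosses the hyperplane $x_1=0$.

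Near $\gamma_\alpha$, at $\xi=0$, a reflection multiplies $|v_1|$ to first order by $|b-y|/|b-y'|$, where $y$ and $y'$ are the points at which the incoming and the reflected line enter $\mathcal F$. So $\sigma$ is the mean of the logarithm of this ratio over $\gamma_\alpha$. Reversal of direction, composed with a mirror symmetry, preserves $\gamma_\alpha$ and $|d\phi|$. It turns $|b-y'|$ into the distance from $b$ to the point where the incoming line leaves $\mathcal F$, which is less than $|b-y|$. Hence $\sigma>0$ on $\gamma_\alpha$, and so near it.
\end{proof}

\subsection{The Melnikov potential}

Let $T_\eps$ be the billiard map of $Q=1+\eps P$, and put $\Delta(x)=\sum x_j^2/a_j^2$. The generating function of a reflection $v\mapsto v'$ is the support function of the table, evaluated at $v-v'$. Here $|v-v'|=2\mathcal J/\sqrt\Delta$, while the normal displacement of the boundary is $\eps P/(2\sqrt\Delta)$ to first order. Therefore each integral $H$, with Hamiltonian field $X_H$, satisfies
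\begin{equation}\label{eq:h}
H\circ T_\eps-H=\eps X_Hh+O(\eps^2),\qquad h(\ell)=\pm\mathcal J\,\frac{P(b(\ell))}{\Delta(b(\ell))}.
\end{equation}
The sign depends only on conventions. The function $h$ is analytic on $\Lambda\times\R\mathbf P^1$, and $h(\bph,I,\infty)=h(\bph+\bka,I,0)$. For $\xi\ne0,\infty$ define
\[
M=\sum_{k\in\Z}(\partial_\tau h)\circ T_0^k .
\]
For typical $I$, write $h(\bph,I,0)=\bar h+\chi(\bph+\brho)-\chi(\bph)$ with $\bar h$ constant and $\chi$ analytic. The \emph{Melnikov potential} is
\begin{equation}\label{eq:L}
L=\lim_{n\to\infty}\Bigl(\sum_{k=-n}^{n-1}(h\circ T_0^k-\bar h)-\chi(\bph+\bka+n\brho)+\chi(\bph-n\brho)\Bigr).
\end{equation}
The convergence is geometric, and $\partial_\tau L=M$. Both functions are analytic on the torus $(\T^{d-2}\times\R^*)/T_0$. Its characters are
\begin{equation}\label{eq:char}
e^{\ii\bm\cdot\bph}|\xi|^{\ii\nu}(\operatorname{sgn}\xi)^l,\qquad\bm\cdot\brho+\nu\sigma=\pi l,\qquad(\bm,l)\in\Z^{d-1}.
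\end{equation}
Up to a non-zero factor, the Fourier coefficient $\widehat M(\bm,l;I)$ is the integral of $\partial_\tau h$ against the conjugate character over $\T^{d-2}\times\R^*$, with the measure $d\bph\,d\xi/|\xi|$. It is analytic in $I$.

\begin{lemma}\label{lem:quad}
If $P$ is quadratic on $\E$, then $M=0$.
\end{lemma}

\begin{proof}
We may assume that $P$ is a quadratic polynomial. The perturbed table is then an ellipsoid, with its own function $F_1+\eps F'+O(\eps^2)$. That function vanishes to second order on the lines of the perturbed hyperplane, so $F'=0$ on $\Lambda$. By \eqref{eq:h}, $X_{F_1}h=F'-F'\circ T_0$, and the sum telescopes.
\end{proof}

\section{The Melnikov potential and elliptic functions}\label{sec:elliptic}

This section proves a strong converse of Lemma \ref{lem:quad}.

\begin{theorem}\label{th:harmonics}
Let $P$ be real-analytic and not quadratic on $\E$. Then, for almost every $I$, there are two linearly independent vectors $(\bm,l)$ with $\widehat M(\bm,l;I)\ne0$.
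\end{theorem}

We will determine the Taylor coefficients of $P$ along $\Gamma$, one at a time.

\subsection{The elliptic curve of planar trajectories}

Parametrize $\Gamma$ by $(x_2,x_3)=(\sqrt{a_2}\sin\theta,\sqrt{a_3}\cos\theta)$, and put $w=e^{\ii\theta}$. The Jacobi coordinate along $\Gamma$ is
\[
\lambda=a_2\cos^2\theta+a_3\sin^2\theta=a_2a_3\Delta.
\]
Let $R(\lambda)=(\alpha-\lambda)(a_2-\lambda)(a_3-\lambda)$. Denote by $\rho(\alpha)$, $\kappa(\alpha)$ the $\phi$-components of $\brho$, $\bka$ on $\gamma_\alpha$, taken in $(-\pi,\pi)$.

We recall the classical description of $\gamma_\alpha$, see \cite{DRbook,DR}. With a suitable origin, $\phi$ is related to the point $b(\ell)$ by
\begin{equation}\label{eq:phi}
\phi=k(\alpha)\int_0^\theta\frac{d\theta}{\sqrt{\lambda-\alpha}},\qquad\text{so that}\qquad\lambda_\phi^2=\frac{4R(\lambda)}{k(\alpha)^2}.
\end{equation}
The function $w(\phi)$ maps a strip $0<\Im\phi<K(\alpha)$, taken modulo $2\pi$, conformally onto the unit disc slit along the real segment on which $-\infty\le\lambda\le\alpha$. The upper boundary covers the slit twice. On it, $w$ is critical only at the points $\phi_b\in\{\ii K,\pi+\ii K\}$, which go to the tips of the slit. Both $w$ and the $\pi$-periodic elliptic function $\lambda$ are even about $\phi_b$, and
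\begin{equation}\label{eq:half}
\lambda(\phi_b\pm\rho/2)=0,\qquad\lambda(\phi_b\pm\kappa/2)=a_1 .
\end{equation}
Up to sign, $\rho$ and $\kappa$ are the rotation angles of two elliptic billiards, so they are strictly monotonic in $\alpha$.

\begin{lemma}\label{lem:pencil}
Let $j,j'\in\Z$. Suppose that $\lambda(\phi,\alpha)$ and $\lambda(\phi+j\rho+j'\kappa,\alpha)$ are both constant along an analytic curve $\phi=\phi(\alpha)$. If $j\ne0$, both constants equal $0$. If $j'\ne0$, both equal $a_1$.
\end{lemma}

\begin{proof}
Let the constants be $s,s'$. Put $A_s=(s,\sqrt{R(s)})$ on the cubic $y^2=R(\lambda)$, with the origin at infinity. By \eqref{eq:half},
\[
\pm A_{s'}\pm A_s=\pm2jA_0\pm2j'A_{a_1}
\]
identically in $\alpha$. Continue this identity along a small loop around $\alpha=0$. The point $A_0$ changes sign, and each $A_s$ with $s\ne0$ is unchanged. If $j\ne0$ and $(s,s')\ne(0,0)$, subtraction shows that $A_0$ has finite order for all $\alpha$. This is impossible, as $\rho$ is not constant. For $j'$, use a loop around $\alpha=a_1$.
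\end{proof}

To first order in $\xi$ and $\zeta$, the remaining coordinates of $b(\ell)$, $\ell\in W$, are
\begin{equation}\label{eq:linear}
x_1=c_1(\phi,\alpha)\xi,\qquad x_j=c_j(\phi,\alpha)\zeta_j+\overline{c_j(\phi,\alpha)\zeta_j}\quad(j\ge4).
\end{equation}
Let $\mu_1(\alpha)=-e^\sigma$ and $\mu_j(\alpha)$ be the factors by which $T_0$ multiplies $\xi$ and $\zeta_j$ along $\gamma_\alpha$.

\begin{lemma}\label{lem:floquet}
Let $j\in\{1,4,\dots,d\}$.
\begin{itemize}
\item[(a)] The function $c_j$ is meromorphic in $\phi$. Its poles are simple and are the points with $w=0$. Its zeros lie over $\lambda=a_j$, and occur for only one of the two possible values of $\lambda_\phi$.
\item[(b)] Near $\phi_b-\rho/2$, in the coordinate $t=\lambda(\phi)$,
\[
\lambda(\phi+\rho)=-t-\frac12\Bigl(\frac1\alpha+\frac1{a_2}+\frac1{a_3}\Bigr)t^2+O(t^3),\qquad
\frac{\mu_jc_j(\phi+\rho)}{c_j(\phi)}=1+\frac t{a_j}+O(t^2).
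\]
\end{itemize}
\end{lemma}

\begin{proof}
Work in the $(x_j,x_2,x_3)$-space. The ellipsoid has Jacobi coordinates $\lambda,\lambda'$ there, with $x_j^2=\mathrm{const}\cdot(\lambda-a_j)(\lambda'-a_j)$. Consider the surface of lines with caustics $\alpha$ and $a_j$. It is parametrized by $(\phi,\xi)$ if $j=1$. If $j\ge4$, we take the complex surface $\bar\zeta_j=0$, parametrized by $(\phi,\zeta_j)$. By Jacobi's separation of variables, the form
\[
\frac{d\lambda}{(\lambda-a_j)\sqrt{R(\lambda)}}+\frac{d\lambda'}{(\lambda'-a_j)\sqrt{R(\lambda')}}
\]
takes a constant value on the Hamiltonian field of each integral, in particular on $\partial_\phi$. Letting $\xi$ or $\zeta_j$ tend to zero, we get
\begin{equation}\label{eq:logc}
\partial_\phi\log c_j=\frac{\lambda_\phi+e_j}{2(\lambda-a_j)}+\mathrm{const},\qquad e_j^2=\frac{4R(a_j)}{k(\alpha)^2}.
\end{equation}
The residues are $-1$ over $\lambda=\infty$. Over $\lambda=a_j$ they are $1$ or $0$, according as $\lambda_\phi=e_j$ or $-e_j$. This proves (a).

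Put $\phi_0=\phi_b-\rho/2$. Then $\lambda(\phi_0+s+\rho)=\lambda(\phi_0-s)$, so $\lambda(\phi+\rho)=-t+R'(0)t^2/(2R(0))+O(t^3)$. The ratio $r=\mu_jc_j(\phi+\rho)/c_j(\phi)$ compares the values of $x_j$ at the ends $b,b'$ of one chord. The equation $F_j=0$ for this chord reads
\[
\sum_{k=2,3}\frac{(rb_k-b'_k)^2}{a_k-a_j}=(r-1)^2 .
\]
At $\phi_0$ we have $b=b'$, and this point is not on the confocal conic with parameter $a_j$. Hence $r(\phi_0)=1$. Finally, \eqref{eq:logc} gives $\partial_\phi\log r=\lambda_\phi/a_j$ at $\phi_0$.
\end{proof}

For $j\ge4$, the points of $0\le\Im\phi\le K$ with $\lambda=a_j$ differ by multiples of $\pi$, and $e_j$ is imaginary. Interchanging $\zeta_j$ and $\bar\zeta_j$ if necessary, \emph{we assume that $c_j$ has no zeros in this strip}.

\subsection{Continuation to the slit}

Fix non-negative integers $\beta=(\beta_1,\beta_4,\dots,\beta_d)$ with sum $N$, and a real-analytic real function $p(\theta)$ on $\Gamma$. Put
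\[
\mu=\prod\mu_j^{\beta_j},\qquad c=\prod c_j^{\beta_j},\qquad g(\phi,\alpha)=p(\theta(\phi,\alpha))\,c(\phi,\alpha),
\]
and
\[
G(\phi,\alpha)=\begin{cases}g(\phi,\alpha),&\beta_1>0,\\ g(\phi,\alpha)-\tilde\mu(\alpha)\,g(\phi+\kappa,\alpha),&\beta_1=0,\end{cases}
\]
where $\tilde\mu$ is analytic and does not vanish. Let $\widehat G_m(\alpha)$ be the Fourier coefficients of $G$ in $\phi$.

\begin{proposition}\label{prop:planar}
Let $\mathbf D$ be a small complex disc about a real value of $\alpha$ at which $\rho'\ne0$. Suppose that, for all large $|m|$,
\begin{equation}\label{eq:res}
\widehat G_m(\alpha)=0\quad\text{whenever}\quad\alpha\in\mathbf D,\quad\mu(\alpha)e^{\ii m\rho(\alpha)}=1 .
\end{equation}
Then $\lambda p$ is a trigonometric polynomial in $\theta$ of degree at most $2-N$. In particular, $p=0$ if $N>2$.
\end{proposition}

We use the following facts on hyperfunctions \cite[Sections 8.5 and 9.3]{Hor}. A holomorphic function in a wedge has a boundary value on the edge, without any growth condition. Its analytic wave front set lies in the dual cone and transforms naturally under analytic submersions. It is empty over a point exactly when the function extends holomorphically to that point.

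\begin{proof}
For large $|m|$, the zeros of $\mu e^{\ii m\rho}-1$ in $\mathbf D$ are simple. Each point of a smaller disc is the centre of a circle of radius $O(1/|m|)$ on which this function is bounded away from zero, uniformly in $m$. From now on, $\alpha$ lies in that smaller disc. Suppose that $g$ is holomorphic in a wedge
\begin{equation}\label{eq:wedge}
0\le\Im\phi<H(\Re\alpha)-C|\Im\alpha|,
\end{equation}
with $H>0$ real-analytic. By \eqref{eq:res} and the maximum principle, the series
\[
U=\sum_{|m|\ge m_0}\frac{\widehat G_m(\alpha)}{\mu e^{\ii m\rho}-1}\,e^{\ii m\phi}
\]
is holomorphic in such a wedge too, with a larger $C$. Up to a trigonometric polynomial in $\phi$, we have
\begin{equation}\label{eq:chain}
S_k:=\sum_{j=-k}^{k-1}\mu^jG(\phi+j\rho)=\mu^kU(\phi+k\rho)-\mu^{-k}U(\phi-k\rho).
\end{equation}

Take boundary values on the edge $\{\alpha\in\R,\ \Im\phi=H(\alpha)\}$, with coordinates $(\Re\phi,\alpha)$. The wave front set of $U$ consists of multiples of covectors $d\Re\phi+s\,d\alpha$ with $|s|\le C$. For $U(\phi+k\rho)$, the condition becomes $|s-k\rho'|\le C$. This has two consequences.
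\begin{itemize}
\item[(A)] A given covector which is not a multiple of $d\alpha$ is outside the wave front set of $S_k$ for large $k$.
\item[(B)] Suppose that $\rho(\alpha_0)/\pi$ is irrational, and that $g$ has finitely many singular points on the circle $\alpha=\alpha_0$ of the edge. Then $S_k$ is holomorphic at a given point of this circle for large $k$.
\end{itemize}
To see (B), fix $k_1$ with $k_1|\rho'|>2C$. If $G$ is regular at $\phi,\dots,\phi+k_1\rho$, then $U(\phi)$ and $\mu^{k_1}U(\phi+k_1\rho)$ differ by an analytic function and have disjoint wave front sets. So $U$ is regular at $\phi$. Hence $U$ has finitely many singular points on the circle, and $\phi\pm k\rho$ avoid them for large $k$.

\smallskip
\emph{Step 1: $p$ extends to the slit disc.} For real $\alpha$, let $V(\theta,\alpha)=\Im\phi(\theta,\alpha)$. Let $\mathsf r(\alpha)\le K(\alpha)$ be the largest number such that $p$ extends holomorphically to $0\le V<\mathsf r(\alpha)$. Suppose that $\mathsf r<K$ somewhere. Then $p$ has a singular point $\theta_*$ on the curve $V=\mathsf r(\alpha)$. For $\alpha'$ near $\alpha$ the two domains of extension have connected intersection, and so
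\begin{equation}\label{eq:support}
\mathsf r(\alpha')\le V(\theta_*,\alpha'),
\end{equation}
with equality at $\alpha$. Thus $\mathsf r<K$ on an interval. There $\mathsf r$ is Lipschitz, since $V$ is, and it is semiconcave by \eqref{eq:support}. Choose a point $\alpha_0$ at which $\mathsf r$ is twice differentiable and $\rho/\pi$ is irrational. Take a quadratic polynomial $H$ with $H(\alpha_0)=\mathsf r(\alpha_0)$ and $H\le\mathsf r$ nearby. Then $g$ is holomorphic in a wedge \eqref{eq:wedge} near $\alpha_0$.

By \eqref{eq:support}, each singular point on $V=\mathsf r(\alpha_0)$ satisfies $\partial_\alpha V=H'(\alpha_0)$. If there were infinitely many, the periodic harmonic function $\partial_\alpha V$ would be constant on this curve. As it vanishes for real $\theta$, it would be a multiple of $V$. Then $\partial_\alpha\log\partial_\theta\phi$ would not depend on $\theta$, contrary to \eqref{eq:phi}. So (B) applies.

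Near a singular point $z$ of $g$ on this circle we thus have an identity
\begin{equation}\label{eq:web}
\sum_{n=0}^{q}A_n\,p_n(\theta_n)=\text{a function holomorphic at }z .
\end{equation}
Here the $A_n$ are holomorphic and non-zero at $z$. The $\theta_n$ are functions $\theta(\phi+j\rho+j'\kappa,\alpha)$ with distinct pairs $(j,j')$, and $\theta_0=\theta$. The $p_n$ are one-sided germs of $p$. The values $\lambda=0,a_1$ are taken only on the slit. So, by Lemma \ref{lem:pencil}, the curves $C_n=\{\theta_n=\theta_n(z)\}$ are distinct. In particular, the functions $\partial_\alpha\theta_n/\partial_\phi\theta_n$ are distinct.

Apply all derivatives of order $q$ to \eqref{eq:web}. We get a Vandermonde system for the $p_n^{(q)}(\theta_n)$. It expresses them through $1$ and the lower derivatives, with coefficients meromorphic at $z$. Hence all derivatives of the $p_n$ span a finite-dimensional space over the meromorphic germs. Each $p_n$ therefore satisfies a non-trivial, possibly inhomogeneous, linear differential equation with coefficients holomorphic at $z$. Fixing a generic real $\alpha$ near $\alpha_0$ in this equation, we see that $p_n$ continues along every path in a punctured disc about $\theta_n(z)$.

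Now continue \eqref{eq:web}, in the complement of the curves $C_n$, towards a point of $C_0$ which lies on no other $C_n$. All the other terms are holomorphic there. So a branch of $p_0$ is holomorphic at $\theta_0(z)$, and then so is $p_0$ itself. This contradiction shows that $\mathsf r=K$.

\smallskip
\emph{Step 2: the slit away from $\lambda=0$.} Since $\alpha$ can be decreased, $p$ is regular at the tips of the slit. Take $H=K$. The function $w$ is real on the edge, so a wedge \eqref{eq:wedge} is mapped into the domain of $p$. Away from the tips, $g$ is the product of the analytic function $w^Nc$ and a pull-back by $w$ of one of the two boundary values of $w^{-N}p$. Thus its wave front set consists of multiples of $dw$.

Suppose that one of these boundary values is singular at $w_0$, and that $w^Nc\ne0$ on the corresponding curve $w=w_0$ in the edge. At each point of that curve, a multiple of $dw$ lies in the wave front set of $g$. By (A), it also lies in the wave front set of another term $g(\phi+j\rho+j'\kappa)$ of $S_k$. Here $j'\in\{0,1\}$, and $j'=0$ if $\beta_1>0$. One pair $(j,j')\ne(0,0)$ serves uncountably many points, so $w(\phi+j\rho+j'\kappa)$ is constant along the curve. By Lemma \ref{lem:pencil}, either $\lambda(w_0)=0$, or else $\lambda(w_0)=a_1$, $\beta_1=0$ and $(j,j')=(0,1)$.

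Hence both boundary values are analytic where $\lambda\ne0,a_1$. At a point with $\lambda=a_1$, at least one of them is analytic. Indeed, if $\beta_1>0$, then $c\ne0$ on one of the two curves $\phi_b\pm\kappa/2$. If $\beta_1=0$, then $c\ne0$ on both, and the shift of $\phi_b+\kappa/2$ by $\kappa$ does not lie over $\lambda=a_1$, because $\kappa$ is not constant. The two boundary values coincide near the tips. It follows that $p$ is holomorphic across the part of the slit where $\lambda>0$, and that $g$ is regular on the edge except over $\lambda=0$.

\smallskip
\emph{Step 3: the two points with $\lambda=0$.} By Lemma \ref{lem:pencil}, we can choose $\alpha_0$ at which $\rho,\kappa,\pi$ are rationally independent. Apply (B) at $\phi_b-\rho/2$. Only two terms of $S_k$ can be singular there, so $g(\phi)+\mu g(\phi+\rho)$ is holomorphic. Regard $p$ as a function of the local coordinate $\lambda$. Then
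\begin{equation}\label{eq:pair}
p(t)+r(t,\alpha)\,p\bigl(t'(t,\alpha)\bigr)\quad\text{is holomorphic at }(0,\alpha_0),
\end{equation}
where $t'=\lambda(\phi+\rho)$ and $r=\mu c(\phi+\rho)/c(\phi)$. By Lemma \ref{lem:floquet}(b),
\[
r(0,\alpha)=1,\qquad\partial_\alpha r=O(t^2),\qquad\partial_\alpha t'=\frac{t^2}{2\alpha^2}+O(t^3).
\]
Differentiate \eqref{eq:pair} in $\alpha$ at fixed $t$, and put $\alpha=\alpha_0$. We get $p'+Ap=B/\lambda^2$, with $A$, $B$ holomorphic at $\lambda=0$. Hence
\[
p=\lambda^{-1}u_0(\lambda)+u_1(\lambda)\log\lambda,\qquad u_1'+Au_1=0,
\]
with $u_0,u_1$ holomorphic. The coefficient of the logarithm in \eqref{eq:pair} must vanish. At $t=0$ this gives $2u_1(0)=0$, so $u_1=0$.

Thus $p$ is single-valued at these two points, with at most simple poles, and its boundary values coincide on the whole slit. By Step 2, $w^{-N}p$ is regular at $w=0$. Therefore $w^{2-N}\lambda p$ is holomorphic for $|w|\le1$. Since $\lambda p$ is real on $|w|=1$, the statement follows.
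\end{proof}

\subsection{Proof of Theorem \ref{th:harmonics}}

Suppose that the conclusion fails on a set of positive measure. There are countably many rational lines, and the Fourier coefficients are analytic in $I$. So there is a line $\mathfrak l$ through the origin such that $\widehat M(\bm,l;\cdot)\equiv0$ for $(\bm,l)\notin\mathfrak l$. By Lemma \ref{lem:quad}, we may subtract quadratic polynomials from $P$.

Use $\theta,x_1,x_4,\dots,x_d$ as coordinates on $\E$ near $\Gamma$, and write $P=\sum_\beta P_\beta(\theta)x^\beta$. Suppose that all terms of degree less than $N$ vanish, and fix $\beta$ with sum $N$. Let $f(\phi,\alpha,\xi)$ be the Taylor coefficient of $\zeta_4^{\beta_4}\cdots\zeta_d^{\beta_d}$ in $(P/\Delta)\circ b$. By \eqref{eq:linear}, the coefficient of $\xi^{\beta_1}$ in $f$ is the function $g=pc$ with $p=P_\beta/\Delta$. If $\beta_1=0$, then $f(\phi,\alpha,\infty)=\tilde\mu\,g(\phi+\kappa,\alpha)$, where $\tilde\mu$ is the factor by which the reflection off $\mathcal F$ multiplies this monomial.

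Take $\bm=(m,\beta_4,\dots,\beta_d)$ with $(\bm,l)\notin\mathfrak l$. Divide $\widehat M$ by $\prod_{j\ge4}|\zeta_j|^{\beta_j}$ and let $\zeta\to0$. For real $\alpha$ we obtain
\begin{equation}\label{eq:mellin}
\frac1{2\pi}\iint\xi\partial_\xi f\;e^{-\ii m\phi}|\xi|^{-\ii\nu}(\operatorname{sgn}\xi)^l\,d\phi\,\frac{d\xi}{|\xi|}=0,
\end{equation}
with $\nu=\nu(\alpha)$ given by \eqref{eq:char}. Since $f$ is analytic at $\xi=0$ and $\xi=\infty$, the integral is meromorphic in $\nu\in\mathbf C$. It is also holomorphic for $\alpha$ in a complex disc $\mathbf D$, which does not depend on $m,l$. Thus \eqref{eq:mellin} persists on $\mathbf D$ as an identity of meromorphic functions.

Let $\alpha\in\mathbf D$ satisfy $\mu e^{\ii m\rho}=1$. Then $\ii\nu(\alpha)=\beta_1$ for some $l\equiv\beta_1\pmod2$, and $l/m=\rho/\pi+O(1/|m|)$. Centre $\mathbf D$ at a point where $\rho'\ne0$ and $\rho/\pi$ is irrational, and make it small. Then $(\bm,l)\notin\mathfrak l$ for large $|m|$. If $\beta_1>0$, the polar part of the integral is $2\beta_1\widehat G_m/(\beta_1-\ii\nu)$. If $\beta_1=0$, its value at $\nu=0$ is $-2\widehat G_m$. In both cases \eqref{eq:res} holds.

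By Proposition \ref{prop:planar}, $P_\beta$ is a trigonometric polynomial of degree at most $2-N$. For $N=0,1,2$ we can therefore remove the terms of degree $N$ by subtracting a quadratic polynomial. For $N\ge3$ they vanish. The remainder is analytic on the connected hypersurface $\E$ and flat along $\Gamma$, hence zero. So $P$ is quadratic on $\E$, a contradiction. \qed

\section{Double excursions}\label{sec:double}

Let $P$ be as in Theorem \ref{th:cone}. Fix a typical $I_0$ for which Theorem \ref{th:harmonics} holds. We regard $L$ and $M$ at $I_0$ as functions of $(\bph,\tau)\in\R^{d-2}\times\R$, with $\xi=e^\tau$. They are periodic with respect to a lattice of full rank. The lines $\bph=\mathrm{const}$ are dense in the quotient torus, and $L$ is not a function of a single linear form.

\subsection{Zeros of the Melnikov function}

Call a zero of $M$ \emph{regular} if, near it, $M$ is the product of a non-vanishing analytic function and $(\tau-\tau_0(\bph))^q$, with $\tau_0$ analytic and $q$ odd. The function $M=\partial_\tau L$ is non-zero and has mean zero, so it changes sign on every line $\bph=\mathrm{const}$. By the Weierstrass preparation theorem, these sign changes are regular zeros for almost every $\bph$.

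\begin{lemma}\label{lem:zeros}
There are a unit vector $\omega\in\R^{d-2}$, regular zeros $y_1,y_2$ and a sign $\varsigma$ such that:
\begin{itemize}
\item[(a)] $\omega\cdot\partial_{\bph}L\ge0$ at the zeros of $M$ near $y_1$;
\item[(b)] $\omega\cdot\bigl(\partial_{\bph}L(y_1')+\partial_{\bph}L(y_2')\bigr)>0$ whenever $y_1'$, $y_2'$ are near $y_1$, $y_2$ and $\varsigma M(y_1')=-\varsigma M(y_2')>0$.
\end{itemize}
If $d=3$, this can be achieved for each of $\omega=1$ and $\omega=-1$.
\end{lemma}

\begin{proof}
If $\omega\cdot\partial_{\bph}L>0$ at a regular zero, take $y_1=y_2$ to be this zero. Suppose that this is impossible. We claim that $dL=0$ on some sheet $\tau=\tau_0(\bph)$ of regular zeros. This is clear when $\omega$ is at our disposal.

Let $d=3$ and let $\omega$ be prescribed. Near a global maximum point $(\phi_*,\tau_*)$ of $L$, let $L_*(\phi)$ be the maximum of $L(\phi,\cdot)$ over a short interval about $\tau_*$. For $\phi\ne\phi_*$ close to $\phi_*$, it is attained on one of finitely many arcs of regular zeros. So the Lipschitz function $L_*$ satisfies $\omega L_*'\le0$, and equals $\max L$ on one side of $\phi_*$. Then $L=\max L$ on one of these arcs, which proves the claim.

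Put $s=\tau-\tau_0(\bph)$. Near this sheet we have $\partial_{\bph}L=(-\partial\tau_0+O(s))M$, and (a) holds for every $\omega$. If $\partial\tau_0$ is not constant, choose $\omega$ and two points of the sheet at which $\omega\cdot\partial\tau_0$ has different values. Then (b) holds for one of the two signs.

If $\tau_0$ is affine, expand $L=\sum l_k(\bph)s^k$ along the whole hyperplane $s=0$. The $l_k$ are analytic and almost periodic, $l_0$ is constant, $l_1=\dots=l_q=0$, and $l_{q+1}\not\equiv0$. As $L$ is not a function of $s$, there is a first non-constant coefficient $l_k$. For a suitable $\omega$, the function $l=\omega\cdot\partial l_k$ is non-zero. Having mean zero, it takes both signs. Now
\[
\omega\cdot\partial_{\bph}L=-(\omega\cdot\partial\tau_0)M+l(\bph)s^k+O(s^{k+1}),
\]
and the first term cancels in the sum (b). If $k$ is even, take $y_1=y_2$ with $l>0$ and $l_{q+1}\ne0$. If $k$ is odd, then $l_{q+1}$ is a non-zero constant. Take $l(y_1)>0>l(y_2)$, and choose $\varsigma$ so that $s(y_1')>0>s(y_2')$. For $d=3$, these choices are possible for either $\omega$.
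\end{proof}

\subsection{Coordinates near the invariant manifold}

It is enough to consider a sequence of tables \eqref{eq:table} with $\eps\to0$, $\widetilde Q\to Q$, and $\widetilde P\to P$ in $C^\infty$. The symbol $o(\cdot)$ refers to this sequence, and $\tO(\cdot)$ denotes a bound up to a fixed power of $|\log\eps|$. We apply Section \ref{sec:focal} to $\widetilde Q$ and $\widetilde P$, moving $I_0$ by $o(1)$ so that $\brho(I_0)$ stays the same. The resulting Melnikov potentials converge to $L$ with all derivatives. We write $T$ for the perturbed billiard map.

Take the part of $\Lambda$ over a small ball about $I_0$. The derivatives of $T_0^n$ along it grow only polynomially, so it is $r$-normally hyperbolic for every $r$. By the persistence theorem \cite{Fen,HPS}, see also \cite{DLS}, for each $r$ and all small $\eps$ it continues to a locally invariant $C^r$ manifold $\Lambda_\eps$. This manifold has local stable and unstable manifolds with invariant $C^r$ fibrations over $\Lambda_\eps$. All these objects are $C^r$ in $\eps$, uniformly for $\widetilde P$ in bounded sets. Since $\Lambda_\eps$ is symplectic, the restriction $T_\Lambda$ of $T$ to it preserves volume.

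On $\Lambda_\eps$ we use the coordinates $z=(\bph,J)$, where $J=I-\eps\,\partial\chi(\bph)$. By \eqref{eq:h},
\begin{equation}\label{eq:inner}
T_\Lambda(\bph,J)=\bigl(\bph+\brho(J)+O(\eps),\ J+\eps\psi(\bph,J)+O(\eps^2)\bigr),\qquad\psi(\cdot,I_0)=0 .
\end{equation}
Extend them to a chart $(z,X,Y)$, $|X|,|Y|<\delta_0$, depending smoothly on $\eps$. We require that $Y=0$ and $X=0$ be the local unstable and stable manifolds, with $z$ constant on their fibres. For $\eps=0$ we also arrange that $J=I$, that $XY=F$, and that $X=\xi$ on $Y=0$. Then
\begin{equation}\label{eq:local}
T(z,X,Y)=(T_\Lambda z+XY\,\mathsf e,\ \mathsf aX,\ \mathsf bY),
\end{equation}
with $\mathsf e,\mathsf a,\mathsf b$ bounded in $C^2$. The $J$-components of $\mathsf e$ and the functions $\mathsf{ab}-1$ and $\mathsf a(z,0,0)+e^{\sigma(J)}$ are $O(\eps)$ in $C^1$. We fix a small $\delta_0$.

\begin{lemma}\label{lem:passage}
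Consider an orbit which stays in the chart for $n=O(|\log\eps|)$ steps, with $X_0Y_0=O(\eps)$. Then, with $\brho$, $\sigma$, $\psi$ evaluated at $J_0$,
\begin{gather*}
X_nY_n=X_0Y_0(1+\tO(\eps)),\qquad\log|X_n|=\log|X_0|+n\sigma+O(1),\\
\bph_n=\bph_0+n\brho+\tO(\eps),\qquad J_n=J_0+\eps\sum_{k=0}^{n-1}\psi(\bph_0+k\brho)+\tO(\eps^2).
\end{gather*}
If a tangent vector satisfies $d\log|X_0Y_0|=1$, $\bigl|d\log|Y_0|\bigr|\le1/10$ and $dz_0=\tO(\eps)$, then
\[
d\log|X_nY_n|=1+o(1),\qquad\tfrac12\le d\log|X_n|\le2,\qquad dz_n=\tO(|dz_0|+|X_0Y_0|).
\]
\end{lemma}

\begin{proof}
The sequence $|X_k|$ grows and $|Y_k|$ decays geometrically, so $\sum(|X_k|+|Y_k|)=O(\delta_0)$. The first group of estimates follows by summing \eqref{eq:inner} and \eqref{eq:local}.

Products of at most $n$ differentials of $T_\Lambda$ along the orbit have norm $\tO(1)$. Hence $dz_k=\tO(|dz_0|+|X_0Y_0|)$ as long as $d\log|X_k|$ and $d\log|Y_k|$ stay bounded by $2$. During that time, one step changes $d\log|Y_k|$ by $O(|X_k|+|Y_k|+|dz_k|)$, and changes $d\log|X_kY_k|$ by $\eps$ times such a quantity. For small $\delta_0$, induction gives $\bigl|d\log|Y_k|\bigr|\le1/4$ and $d\log|X_kY_k|=1+o(1)$.
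\end{proof}

The same estimates apply to arbitrarily long passages for fixed small $\eps$, when $z_0$ and $Y_0$ are fixed. Indeed, $X_kY_k=O(e^{-n\sigma/2})$, while the products of differentials are $O(e^{n\sigma/10})$. This gives the usual \emph{inclination property}: if the orbit of $z$ stays near $J=I_0$, then the $n$-th image of any segment $\{(z,X,Y_0):|X|<\eta\}$ contains a curve whose $C^1$-distance from the local unstable fibre over $T_\Lambda^nz$ tends to zero.

Applying a power of $T_0^{-2}$, we place the zeros $y_1,y_2$ in the chart. Fix a compact interval $\mathcal X\subset(0,\delta_0)$ containing their $\xi$-coordinates in its interior. Fix $k_0$ such that $T_0^{k_0}$ maps $\{Y=0,\ X\in\mathcal X\}$ into the local stable manifold.

\begin{lemma}\label{lem:excursion}
Let $X\in\mathcal X$, $Y=O(\eps)$, $J=I_0+o(1)$, and $(\bar z,\bar X,\bar Y)=T^{k_0}(z,X,Y)$. With $\tau=\log X$,
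\begin{gather*}
\bar X\bar Y=XY+\eps M(\bph,\tau)+o(\eps),\qquad\bar J=J+\eps\,\partial_{\bph}L(\bph,\tau)+o(\eps),\\
\bar\bph=\bph+\bka(J)+k_0\brho(J)+O(\eps),\qquad\log|\bar Y|=O(1).
\end{gather*}
These relations can be differentiated once in $\tau$ along curves on which $dz/d\tau$ and $dY/d\tau$ are $\tO(\eps)$, with $\tO(\eps)$ in place of $O(\eps)$.
\end{lemma}

\begin{proof}
The second line is Lemma \ref{lem:W}. For $\eps=0$, both $XY$ and $J$ are integrals. So their increments are $\eps$ times functions bounded in $C^2$, and it suffices to compute these functions for $\eps=0$, $Y=0$, $J=I_0$.

Write $J=I+\eps J'+O(\eps^2)$ in the chart. On the local stable and unstable manifolds, the increment of $J$ under $T$ is given by \eqref{eq:inner}. Comparing with \eqref{eq:h}, we get $J'\circ T_0-J'+\partial_{\bph}h=0$ there, for $I=I_0$. Hence the first-order increment
\[
J'\circ T_0^{k_0}-J'+\sum_{k=0}^{k_0-1}(\partial_{\bph}h)\circ T_0^k
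\]
does not change when the orbit is prolonged in either direction. Since $J'=-\partial\chi$ on $\Lambda$, it equals the $\bph$-derivative of \eqref{eq:L}. The same argument applies to $XY=F+\eps F'+O(\eps^2)$, where $F'=0$ on $\Lambda$.
\end{proof}

\subsection{Two consecutive excursions}

A graph $X\mapsto(z(X),X,Y(X))$ over $\mathcal X$ will be called an \emph{admissible curve over $z$} if $z(X)-z$ and $Y(X)$ have $C^1$-norm at most $\eps^{3/2}$.

\begin{proposition}\label{prop:channel}
There are an open ball $\mathcal B\subset\T^{d-2}$ and $b_0>0$ with the following property. Consider an admissible curve over $z=(\bph,J)$, where $\bph\in\mathcal B$ and $J=I_0+o(1)$. Evaluate $\brho,\bka,\sigma,\psi$ at $J$.
\begin{itemize}
\item[(a)] Its $k_0$-th image meets $X=0$ over a point $(\bph+\bka+k_0\brho+O(\eps),\ J+\eps\Theta)$, with $\Theta$ bounded and $\omega\cdot\Theta\ge-o(1)$.
\item[(b)] For some $n=|\log\eps|/\sigma+O(1)$, its $n$-th image meets $X=0$ over a point
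\[
\Bigl(\bph+2\bka+n\brho+\tO(\eps),\ \ J+\eps\Theta+\eps\sum_{k=0}^{n-1}\psi(\bph+\bka+k\brho)\Bigr),
\]
with $\Theta$ bounded and $\omega\cdot\Theta\ge b_0$. Around the intersection, the image has a parametrization by an interval of fixed length in which $|d(XY)|\ge b_0\eps$, $d\log|Y|=O(1)$ and $dz=\tO(\eps)$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $y_j=(\bph_j,\tau_j)$. Choose $\eta$ so small that Lemma \ref{lem:zeros} and the factorization of $M$ hold on the closed boxes $\bph\in\overline{\mathcal B}_j$, $|\tau-\tau_j|\le\eta$. Here $\mathcal B_j$ is a ball about $\bph_j$, so small that $M\ne0$ for $\tau=\tau_j\pm\eta$. Let $\mathcal B$ be the concentric ball with half the radius of $\mathcal B_1$.

By Lemma \ref{lem:excursion}, $\bar X\bar Y=\eps(M(\bph,\tau)+o(1))$ along the image of the curve. This function has a zero within $o(1)$ of the zero of $M$. Lemma \ref{lem:zeros}(a) gives (a).

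For (b), we choose a large $C_1$ and then a small $\eta_1$. Consider the interval of $\tau$ in the first box on which
\begin{equation}\label{eq:range}
\eta_1e^{-2C_1}\le\varsigma M(\bph,\tau)\le\eta_1 .
\end{equation}
In both boxes, $|\partial_\tau M/M|\to\infty$ as $M\to0$. So, for small $\eta_1$, the tangent vectors to the image of this interval, suitably normalized, satisfy the assumptions of Lemma \ref{lem:passage}.

Choose the number $n'$ of steps in the chart with
\[
n'\sigma=|\log(\eps\eta_1)|+C_1+O(1).
\]
We require its parity to make $X_{n'}$ positive, and the angle after these steps to lie in the concentric half of $\mathcal B_2$. Since the rotation by $2\brho(I_0)$ is minimal, this is possible with $O(1)$ independent of $C_1$ and $\eta_1$. As long as the orbit stays in the chart,
\[
\tau':=\log X_{n'}=\log(|M|/\eta_1)+C_1+O(1).
\]
Thus, for large $C_1$, a subinterval of \eqref{eq:range} is mapped onto a graph over $|\tau'-\tau_2|\le\eta$.

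Apply Lemma \ref{lem:excursion} once more. Let $y_1'$, $y_2'$ be the positions in the two boxes. After $n=n'+2k_0$ steps we have
\begin{equation}\label{eq:two}
XY=\eps\bigl(M(y_1')+M(y_2')+o(1)\bigr).
\end{equation}
For small $\eta_1$, this has opposite signs at $\tau'=\tau_2\pm\eta$, so it vanishes somewhere. At such a point $M(y_2')=-M(y_1')+o(1)$, and $y_1'$ satisfies \eqref{eq:range}. By compactness and Lemma \ref{lem:zeros}(b), the vector
\[
\Theta=\partial_{\bph}L(y_1')+\partial_{\bph}L(y_2')+o(1)
\]
has $\omega\cdot\Theta$ bounded below by a positive constant. Lemmas \ref{lem:passage} and \ref{lem:excursion} give the stated point, since boundedly many terms $\psi=o(1)$ can be absorbed in $\Theta$.

Finally, use $\tau'$ as the parameter. By Lemma \ref{lem:passage}, the derivative of $M(y_1')$ is at most $3|M(y_1')|$ in modulus. Near the zero of \eqref{eq:two}, the derivative of $M(y_2')$ exceeds $10|M(y_1')|$ in modulus, if $\eta_1$ is small. By \eqref{eq:range}, $|d(XY)|/\eps$ is therefore bounded below on an interval of fixed length. The other two estimates follow from the same lemmas.
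\end{proof}

\section{Drift of the caustics}\label{sec:drift}

The sum of $\psi$ in Proposition \ref{prop:channel}(b) has about $|\log\eps|$ terms, and near resonances it can outweigh the gain $b_0$. We deal with this by maximizing an averaged action over the points which can be reached.

\begin{proof}[Proof of Theorem \ref{th:cone}(a)]
Suppose that the statement is false. Then there is a sequence of tables as above, along which the oscillation of $\bal$ on trajectories tends to zero uniformly.

\smallskip
\emph{The reachable set.} Let $\mathcal O$ be the union of the forward images of the $\eps$-neighbourhood of a point of $\Lambda_\eps$ with $J=I_0$. Let $\mathcal U$ be the set of $z$ such that $(z,0,Y)\in\mathcal O$ for some $Y$. It is open and non-empty, and $J=I_0+o(1)$ on it by our assumption. By \eqref{eq:local}, $T_\Lambda\mathcal U\subset\mathcal U$. So recurrent points are dense in $\mathcal U$, and its closure $\K$ is compact and invariant under both $T_\Lambda$ and $T_\Lambda^{-1}$. By the inclination property, applied at recurrent points, $\mathcal O$ contains an admissible curve over each point of $\K$. Therefore both moves of Proposition \ref{prop:channel} lead from $\K$ to $\K$.

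Let $(\bph_*,J_*)$ maximize $\omega\cdot J$ on $\K$. From now on $\brho,\bka,\sigma$ are evaluated at $J_*$, and
\[
n=\lfloor|\log\eps|/\sigma\rfloor,\qquad\Psi=\omega\cdot\psi(\cdot,J_*).
\]
The function $\Psi$ is $o(1)$ with all derivatives.

\smallskip
\emph{Resonant harmonics.} Let $\mathsf d(\bm)$ be the distance from $\bm\cdot\brho/2\pi$ to $\Z$, and put $N_j=n^{10^j}$. Consider the linear span of the vectors $\bm$ with $|\bm|\le n^{1/(2d)}$ and $\mathsf d(\bm)\le1/N_j$. These spans decrease with $j$, so those for $j$ and $j+1$ coincide for some $j\le d$. Put $N=N_j$.

If $|\bm|\le n^{1/(2d)}$ and $\mathsf d(\bm)\le1/N$, then Cramer's rule gives $q\bm=\sum q_k\bm_k$, with $\mathsf d(\bm_k)\le N^{-10}$ and with integers $q\ge1$, $q_k$ of size $O(\sqrt n)$. Since $q\,\mathsf d(\bm)<1/2$, we get $\mathsf d(\bm)\le\mathsf d(q\bm)\le N^{-9}$. The harmonics of $\Psi$ with $|\bm|>n^{1/(2d)}$ contribute less than any power of $1/N$. Solving the cohomological equation for the harmonics with $|\bm|\le n^{1/(2d)}$ and $\mathsf d(\bm)>1/N$, we obtain
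\[
\Psi(\bph)=\Phi(\bph+\brho)-\Phi(\bph)+\Psi_0(\bph),\qquad\|\Phi\|_{C^1}=O(N)=\tO(1),
\]
where, uniformly in $\bph$,
\begin{equation}\label{eq:split}
\frac1{N^3}\sum_{k=0}^{N^3-1}\Phi(\bph+k\brho)=O(N^{-1}),\qquad\Psi_0(\bph+k\brho)-\Psi_0(\bph)=O(N^{-6})\quad(|k|\le3N^3).
\end{equation}

\smallskip
\emph{The averaged action.} Let $z_0=(\bph_0,J_0)$ maximize on $\K$ the function
\[
\mathcal H(\bph,J)=\omega\cdot J-\eps\Phi(\bph)-|J-J_*|^2 .
\]
Comparison with $(\bph_*,J_*)$ gives $J_0-J_*=\tO(\sqrt\eps)$. Below we apply to $z_0$ only $\tO(1)$ iterates of $T_\Lambda^{\pm1}$ and a bounded number of moves. They change $J$ by $\tO(\eps)$, and the last term of $\mathcal H$ by $o(\eps)$. Freezing $\brho$ and $\bka$ at $J_*$ causes errors $\tO(\sqrt\eps)$ in the angles, whose effect on $\mathcal H$ is also $o(\eps)$.

A bounded power of $T_\Lambda$ brings any angle into $\mathcal B$, and changes $J$ by $o(\eps)$. Composing with such powers, we may make both moves at any angle, and assume that they shift it by $\bka$ and by $2\bka+n\brho$ respectively. Put $E(\bph)=\Phi(\bph)-\Phi(\bph+\bka)$. Up to $o(1)$, the increment of $\mathcal H/\eps$ from a point with angle $\bph$ is
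\begin{align}
&=k\Psi_0(\bph)&&\text{under }T_\Lambda^k,\ |k|\le3N^3,\label{eq:m0}\\
&\ge E(\bph)&&\text{under the first move},\label{eq:m1}\\
&\ge b_0+E(\bph)+n\Psi_0(\bph+\bka)+E(\bph+\bka+n\brho)&&\text{under the second move}.\label{eq:m2}
\end{align}

Call a point of $\K$ \emph{almost maximal} if $\mathcal H\ge\mathcal H(z_0)-o(\eps)$ there. Let $\bph$ be the angle of such a point. Taking $k=\pm3N^3$ in \eqref{eq:m0}, we find that $N^3\Psi_0(\bph)=o(1)$. So its iterates with $|k|\le3N^3$ are almost maximal too. By \eqref{eq:m1}, $E(\bph+k\brho)\le o(1)$ for these $k$. The mean of these numbers is $o(1)$, by \eqref{eq:split}. Consequently
\begin{equation}\label{eq:almost}
\frac1{N^3}\sum_{|k|\le3N^3}|E(\bph+k\brho)|=o(1),\qquad\max_{|k|\le3N^3}n\,|\Psi_0(\bph+k\brho)|=o(1).
\end{equation}

Apply this to $z_0$, and choose $k_1\in[0,N^3]$ with $E(\bph_0+k_1\brho)=o(1)$. The first move from $T_\Lambda^{k_1}z_0$ leads to an almost maximal point. Hence \eqref{eq:almost} holds also for $\bph=\bph_0+\bka+k_1\brho$. So there is $k\in[0,N^3]$ for which the three numbers
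\[
E(\bph_0+k\brho),\qquad n\Psi_0(\bph_0+\bka+k\brho),\qquad E(\bph_0+\bka+(k+n)\brho)
\]
are all $o(1)$. By \eqref{eq:m2}, the second move from $T_\Lambda^kz_0$ leads to a point of $\K$ where $\mathcal H\ge\mathcal H(z_0)+\eps(b_0-o(1))$. This contradicts the choice of $z_0$.
\end{proof}

Part (b) of Theorem \ref{th:cone} is proved in Section \ref{sec:three}. We first derive the consequences of that theorem.

\begin{proof}[Proof of Theorem \ref{th:main}]
Represent hypersurfaces near $\E$ as radial graphs $\{u(x)x:x\in\E\}$. The ellipsoids form a finite-dimensional analytic family of such functions $u$. Its tangent space at $u=1$ is the space $\mathcal T$ of functions quadratic on $\E$.

Let $u_\eps$ represent $\E_\eps$. By the implicit function theorem, there are ellipsoids $\tilde u_\eps$, analytic in $\eps$, such that $u_\eps-\tilde u_\eps$ is orthogonal to $\mathcal T$ in $L^2(\E)$. If this difference is not identically zero, it equals $\eps^k(P+O(\eps))$ with $k\ge1$, where $P\ne0$ is analytic and orthogonal to $\mathcal T$. Extend $P$ constantly along the rays. Then $\E_\eps$ has an equation $\widetilde Q_\eps=1+|\eps|^k\widetilde P_\eps$, where $\widetilde P_\eps$ converges in $C^\infty$ to $2P$ or $-2P$ as $\eps$ tends to zero from either side. Theorem \ref{th:cone} applies.
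\end{proof}

\begin{corollary}\label{cor:algebraic}
Let $d\ge3$. For each $N\ge2$ there is $\delta>0$ with the following property. Every polynomial of degree at most $N$ which is sufficiently close to $Q-1$ defines, near $\E$, either an ellipsoid or a table with a trajectory along which $\bal$ changes by more than $\delta$. In the second case, if $d=3$, the billiard has positive topological entropy.
\end{corollary}

\begin{proof}
Among the polynomials of degree at most $N$, choose a complement $\mathcal N$ to the span of the quadratic polynomials and the multiples of $Q-1$. No non-zero element of $\mathcal N$ is quadratic on $\E$. By the implicit function theorem, each polynomial near $Q-1$ has the form $(\widetilde Q-1)(1+S)-\eps P$, with $\widetilde Q$ near $Q$, with $S$ and $\eps\ge0$ small, and with $P$ in the unit sphere of $\mathcal N$. Apply Theorem \ref{th:cone} with $\widetilde P=P/(1+S)$, and use the compactness of that sphere.
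\end{proof}

\section{Topological entropy in dimension three}\label{sec:three}

For $d=3$ the action $J$ is a scalar, and Lemma \ref{lem:zeros} allows us to move it in both directions. So we can repeat the excursions for ever, staying close to one invariant circle.

\begin{proof}[Proof of Theorem \ref{th:cone}(b)]
Apply Proposition \ref{prop:channel} with $\omega=1$ and with $\omega=-1$, using a common interval $\mathcal X$. We get two arcs $\mathcal B_+$ and $\mathcal B_-$. Let $C_2-1$ bound $|\Theta|$ in both cases. Call an admissible curve over $(\phi,J)$ \emph{good} if $|J-I_0|\le C_2\eps$, and if $\phi\in\mathcal B_+$ and $J\le I_0+\eps/2$, or $\phi\in\mathcal B_-$ and $J\ge I_0-\eps/2$. Unstable fibres provide good curves.

Make the double excursion of Proposition \ref{prop:channel}(b) from a good curve, with the corresponding sign $\omega$. Since $\psi=O(\eps)$ in this region, the new action satisfies $|J-I_0|\le(C_2-b_1)\eps$, with a fixed $b_1>0$.

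On the image, consider the points near the intersection with $X=0$ at which $|XY|$ is of order $\eps^2$. Both signs of $X$ occur. With the normalization $d\log|XY|=1$, the last assertion of Proposition \ref{prop:channel} gives $d\log|Y|=O(\eps)$ and $dz=\tO(\eps^2)$ there. By Lemma \ref{lem:passage}, for each integer $n'=2|\log\eps|/\sigma+O(1)$ there is a subarc which $T^{n'}$ maps onto an admissible curve. During these steps $J$ changes by $o(\eps)$. Since $\rho(I_0)/\pi$ is irrational, the values of $n'$ which give a good curve occur with bounded gaps.

Choose two of them, $n'<n''$, with a large but bounded difference. After $n'$ steps, the first subarc has $X\in\mathcal X$, while the second has $|X|<\frac12\min\mathcal X$. Thus each good curve contains two subarcs which become a fixed distance apart, and are mapped onto good curves, within $4|\log\eps|/\sigma$ steps.

Repeating this $k$ times, we obtain $2^k$ orbits which are pairwise separated within $4k|\log\eps|/\sigma$ steps. Hence the entropy is at least $\sigma\log2/(4|\log\eps|)$.
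\end{proof}

\begin{example}
For any distinct positive $a_1,a_2,a_3$ and any monomial $P$ of degree at least three, the billiard within the surface
\[
\frac{x_1^2}{a_1}+\frac{x_2^2}{a_2}+\frac{x_3^2}{a_3}=1+\eps P(x)
\]
near $\E$ has positive entropy and drifting caustics for all small $\eps\ne0$. Indeed, if $P$ were quadratic on $\E$, it would be divisible by $Q$.
\end{example}

\begin{remark}
The number $\delta$ in Theorem \ref{th:main} depends on the deformation. Because recurrence is used in Section \ref{sec:drift}, no bound for the time of the drift is obtained. Our arguments do not cover ellipsoids with equal semi-axes, nor the entropy for $d\ge4$. They also leave open whether the alternative holds for every smooth table in a full neighbourhood of $\E$.
\end{remark}

\end{document}
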